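\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\e}{\mathbf e}
\newcommand{\Id}{\mathrm{Id}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Global Controllability of Zakharov--Kuznetsov Equation]
{Global Exact Controllability of Zakharov--Kuznetsov Equation by One Boundary Control in Arbitrarily Short Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 35Q53; Secondary 93B05, 93C20}
\keywords{Zakharov--Kuznetsov equation, initial-boundary value problem, global exact controllability, critical length}

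\begin{abstract}
The Zakharov--Kuznetsov equation in a rectangle is controlled by the Neumann datum on one side. It is proved that any state from $L_2$ can be steered exactly to any other one in any positive time. There are no restrictions on the size of the states or of the rectangle; in particular, all critical lengths are covered. A corresponding result is obtained for the three-dimensional equation in a bounded cylinder. In the rectangle, exact controllability is shown to fail if the control must vanish on an interval of the side.
\end{abstract}

\maketitle

\section{Introduction. Description of main results}\label{S1}

The Zakharov--Kuznetsov equation (ZK)
\begin{equation}\label{1.1}
u_t+bu_x+u_{xxx}+\Delta_y u_x+uu_x=0,\qquad y\in\mathbb R^d,\quad d=1 \text{ or } 2,
\end{equation}
where $b\in\mathbb R$, describes ion-acoustic waves in a magnetized plasma \cite{ZK,LLS}. For functions independent of $y$ it turns into the Korteweg--de~Vries equation (KdV). Its initial-boundary value problems in bounded domains were studied, among other papers, in \cite{STW,DL,F}.

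For KdV on an interval $(0,R)$ with zero Dirichlet data and the control $u_x(t,R)$, Rosier \cite{R} proved local exact controllability when $R$ lies outside a countable set of critical lengths. At the critical lengths the linearized system is not controllable. There the nonlinear system was studied by power series expansions in \cite{CC,Ce,CeC}, and obstructions to controllability in small time were found in \cite{CKN,NX}. According to the recent preprint \cite{ZL}, which disagrees on this point with \cite{CC,CeC}, for $b=1$ and $R\in2\pi\mathbb N$ certain arbitrarily small states cannot be steered to zero by any control in any time. Global controllability of KdV in small time was obtained in \cite{Cha} with several controls, one of which is an internal force.

For two-dimensional ZK in a rectangle, Faminskii \cite{F} proved the counterpart of Rosier's theorem: small states can be joined if the rectangle is not critical. The linear equation was studied in \cite{CR} with a Dirichlet control and in \cite{CKP} on the torus. For ZK with an added viscous term, approximate controllability on the torus by an internal force was established in \cite{Che}. We know of no result on exact controllability of \eqref{1.1} for large states or in critical rectangles.

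Here both restrictions of \cite{F} are removed, with the same single control and for any control time. The three-dimensional equation is treated as well.

Let $\Omega=(0,R)\times\omega$, where $\omega=(0,L)$ if $d=1$, and $\omega$ is a bounded Lipschitz domain if $d=2$. Put $Q_T=(0,T)\times\Omega$, $B_T=(0,T)\times\omega$. Equation \eqref{1.1} is supplemented with the conditions
\begin{gather}
u\big|_{t=0}=u_0,\label{1.2}\\
u\big|_{x=0}=u\big|_{x=R}=0,\qquad u_x\big|_{x=R}=\nu_1(t,y),\label{1.3}
\end{gather}
and with one of the following conditions on the lateral boundary:
\begin{equation}\label{1.4}
\begin{split}
&a)\ u=0\text{ for }y\in\partial\omega,\\
&b)\ \partial u/\partial n=0\text{ for }y\in\partial\omega,\\
&c)\ u\big|_{y=0}=u_y\big|_{y=L}=0\quad(d=1),\\
&d)\ \text{periodicity in }y\quad(\omega\text{ is an interval or a rectangle}).
\end{split}
\end{equation}
The control $\nu_1$ has to be chosen so that
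\begin{equation}\label{1.5}
u\big|_{t=T}=u_T.
\end{equation}

Functions are real-valued unless stated otherwise. We write $L_p=L_p(\Omega)$ and denote by $\|\cdot\|$ and $(\cdot,\cdot)$ the norm and the scalar product of $L_2$. Integrals without limits are taken over $\Omega$. Let $\psi_l$, $l\ge1$, be an orthonormal basis of $L_2(\omega)$ formed by eigenfunctions of $-\Delta_y$ under condition \eqref{1.4}, and let $\lambda_l\ge0$ be the eigenvalues. Put
\[
V=\Bigl\{\varphi=\sum_l\varphi_l(x)\psi_l(y):\ \varphi_l\in H_0^1(0,R),\
\|\varphi\|_V^2\equiv\sum_l\int_0^R\bigl((\varphi_l')^2+\lambda_l\varphi_l^2\bigr)dx<\infty\Bigr\}.
\]
This is the subspace of $H^1(\Omega)$ defined by the Dirichlet and periodicity conditions in \eqref{1.3}, \eqref{1.4}, and $\|\varphi\|_V=\|\nabla\varphi\|$. The embeddings $V\subset L_2\subset V'$ are compact, and $\partial_x$ is bounded from $L_2$ to $V'$. Let
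\[
X(Q_T)=C([0,T];L_2)\cap L_2(0,T;V),\qquad
\cL=\partial_t+b\partial_x+\partial_x^3+\partial_x\Delta_y .
\]
The symbol $C_w$ stands for weakly continuous maps. By a test function we mean a finite sum $\phi=\sum\vartheta_l(t,x)\psi_l(y)$ with
\[
\vartheta_l\in C^1([0,T];L_2(0,R))\cap C([0,T];(H^3\cap H_0^1)(0,R)).
\]

\begin{definition}\label{D1}
Let $u_0\in L_2$, $\nu_1\in L_2(B_T)$. A weak solution to problem \eqref{1.1}--\eqref{1.4} is a function $u\in C_w([0,T];L_2)\cap L_2(0,T;V)$ such that $u(0)=u_0$ and, for some $\mu_1\in L_2(B_T)$ and all test functions $\phi$,
\begin{equation}\label{1.6}
(u,\phi)\Big|_{t=0}^{t=T}=\int_{Q_T}\Bigl(u\cL\phi+\frac12u^2\phi_x\Bigr)
+\int_{B_T}\bigl(\nu_1\phi_x\big|_{x=R}-\mu_1\phi_x\big|_{x=0}\bigr).
\end{equation}
\end{definition}

\begin{remark}\label{R1}
The function $\mu_1$ plays the role of $u_x|_{x=0}$. For $d=1$ the weak solution is unique (Lemma~\ref{L3.2}) and is the one constructed in \cite{F}. Weak solutions can be restricted to subintervals of time and concatenated. They can also be reversed. Namely, if $(J\varphi)(x,y)=\varphi(R-x,y)$, then \eqref{1.6} shows that $Ju(T-t)$ is a weak solution with the control $-\mu_1(T-t,y)$.
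\end{remark}

The main result is the following.

\begin{theorem}\label{T1}
Let $d=1$, let $R,L,T>0$ and $b\in\mathbb R$ be arbitrary, and let any of the conditions \eqref{1.4} be imposed. Then for all $u_0,u_T\in L_2$ there is a control $\nu_1\in L_2(B_T)$ for which the unique weak solution $u\in X(Q_T)$ to problem \eqref{1.1}--\eqref{1.4} satisfies \eqref{1.5}. If $\|u_0\|,\|u_T\|\le r$, one can take $\|\nu_1\|_{L_2(B_T)}\le c(r,T,b,\Omega)$.
\end{theorem}

\begin{remark}
Theorem~1.4 of \cite{F} requires $u_0$ and $u_T$ to be small and
\begin{equation}\label{1.7}
R\ne2\pi\Bigl(\frac{k^2+km+m^2}{3(b-\lambda_l)}\Bigr)^{1/2}\qquad\text{for all }k,m\in\mathbb N\text{ and }\lambda_l<b.
\end{equation}
In the cases b) and d) our system contains the KdV system of \cite{R}. Thus any two states of KdV can be joined in any time, once the control is allowed to depend on $y$.
\end{remark}

\begin{theorem}\label{T2}
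Let $d=2$, and let $R,T>0$, $b$ and $\omega$ be arbitrary. Then for all $u_0,u_T\in V$ there are a control $\nu_1\in L_2(B_T)$ and a weak solution $u\in X(Q_T)\cap C([0,T];L_4)$ to problem \eqref{1.1}--\eqref{1.4} which satisfies \eqref{1.5}. It is the only weak solution in $L_8(0,T;L_4)$ with these $u_0$ and $\nu_1$. If merely $u_0,u_T\in L_2$, there are still a control $\nu_1\in L_2(B_T)$ and a weak solution satisfying \eqref{1.5}.
\end{theorem}

\begin{remark}
Uniqueness is not asserted in the last statement.
\end{remark}

If \eqref{1.7} fails, Theorem~\ref{T1} does not say that small states are joined by small controls. We prove this when a Dirichlet condition is present in \eqref{1.4}.

\begin{theorem}\label{T3}
Let $d=1$. In the cases a) and c), for any $R,L,T,b$, there are $r_0,c>0$ such that for $r\le r_0$ the control in Theorem~\ref{T1} can be chosen with $\|\nu_1\|_{L_2(B_T)}\le cr^{1/2}$.
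\end{theorem}

Finally, no interval can be removed from the control region.

\begin{theorem}\label{T4}
Let $d=1$ and let $\omega_0\subset(0,L)$ be a non-empty open interval. Consider the final states $u(T)$ of weak solutions for all $T>0$, all $u_0\in L_2$ and all $\nu_1\in L_2(B_T)$ vanishing for $y\in\omega_0$. These states form a set of the first category in $L_2$.
\end{theorem}

The idea of the proof is as follows. A wave $w$ of frequency $N\gg1$, emitted at $x=R$, crosses $\Omega$ in time of order $N^{-2}$. It acts on the slow part of the solution as the force $-\frac12\partial_x\overline{w^2}$, where the bar denotes averaging. Beams slightly inclined to the $x$-axis produce in this way the forces $\partial_{y_j}c(t,y)$. These forces excite oscillations which do not depend on $x$, and their interference with free waves produces the forces $c(t,y)\sin kx$. Hence the boundary control can simulate any internal force, which gives approximate controllability. A fixed point argument makes it exact.

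Several tools are borrowed. Successive enlargement of the set of available forces by means of the quadratic term is the principle of Agrachev and Sarychev \cite{AS}; they start from an internal force, whereas here there is none. Approximate controllability with parameters is combined with Brouwer's theorem as in \cite{AS,Sh}. Lemma~\ref{L2.5} is a form of Russell's principle \cite{Ru}. The second order expansion in the proof of Theorem~\ref{T3} follows the method of \cite{CC,Ce}. Lemmas~\ref{L2.1}, \ref{L3.1} and~\ref{L3.2} adapt arguments of \cite{R,STW,F}.

We use the standard inequalities
\begin{equation}\label{1.8}
\|\varphi\|_{L_6}\le c\|\varphi\|_V,\qquad
\|\varphi\|_{L_4}\le c\|\varphi\|^{(3-d)/4}\|\varphi\|_V^{(d+1)/4},\qquad\varphi\in V,
\end{equation}
and the spaces
\[
E=[L_2,V]_{3/4},\qquad Y=C([0,T];E),\qquad F=L_{10}(0,T;V').
\]
By interpolation $E\subset[L_2,L_6]_{3/4}=L_4$. The embedding $V\subset E$ is compact and dense, and $J$ is an isometry of $L_2$, $E$ and $V$.

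Sections~\ref{S2} and~\ref{S3} contain the linear and nonlinear preliminaries. Internal forces are simulated in Section~\ref{S4}. Theorems~\ref{T1}, \ref{T2} and~\ref{T3} are proved in Section~\ref{S5}, and Theorem~\ref{T4} in Section~\ref{S6}.

\section{Auxiliary linear problems}\label{S2}

Weak solutions of the equation
\begin{equation}\label{2.1}
\cL u=f\in L_2(0,T;V')
\end{equation}
under conditions \eqref{1.2}--\eqref{1.4} are defined as in Definition~\ref{D1}, with $\int_0^T\langle f,\phi\rangle\,dt$ in place of the integral of $u^2\phi_x/2$.

Define in $L_2(0,R)$ the closed operators
\[
A_l\varphi=-\varphi'''+(\lambda_l-b)\varphi',\quad
D(A_l)=\{\varphi\in H^3(0,R):\varphi(0)=\varphi(R)=\varphi'(R)=0\}.
\]
Both $A_l$ and $A_l^*=JA_lJ$ are dissipative, so $A_l$ generates a contraction semigroup $S_l(t)$. Put $S(t)\sum\varphi_l\psi_l=\sum(S_l(t)\varphi_l)\psi_l$. This is a contraction semigroup in $L_2$, and $S(t)^*=JS(t)J$.

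\begin{lemma}\label{L2.1}
For $u_0\in L_2$, $\nu_1\in L_2(B_T)$ problem \eqref{2.1}, \eqref{1.2}--\eqref{1.4} has a unique weak solution. It belongs to $X(Q_T)$ and
\begin{equation}\label{2.2}
\|u\|_{X(Q_T)}+\|\mu_1\|_{L_2(B_T)}\le c\bigl(\|u_0\|+\|\nu_1\|_{L_2(B_T)}+\|f\|_{L_2(0,T;V')}\bigr),
\end{equation}
where $c$ is non-decreasing in $T$. If $\rho\in C^3(\overline\Omega)$ either does not depend on $y$ or vanishes for $y$ near $\partial\omega$, then $\int\rho u^2$ is absolutely continuous in $t$ and
\begin{multline}\label{2.3}
\frac d{dt}\int\rho u^2+\int\bigl(3\rho_xu_x^2+\rho_x|\nabla_yu|^2+2u_x\nabla_y\rho\cdot\nabla_yu\bigr)+\int_\omega\rho\big|_{x=0}\mu_1^2\,dy\\
=\int_\omega\rho\big|_{x=R}\nu_1^2\,dy+\int(b\rho_x+\rho_{xxx}+\Delta_y\rho_x)u^2+2\langle f,\rho u\rangle .
\end{multline}
\end{lemma}

\begin{proof}
First let $u_0,\nu_1,f$ be finite combinations of the $\psi_l$ with smooth compactly supported coefficients. After subtraction of $\nu_1x(x-R)/R$, the semigroups $S_l$ give a solution which is itself a test function. Integration by parts yields the weak formulation and, after multiplication of \eqref{2.1} by $2\rho u$, equality \eqref{2.3}, both with $\mu_1=u_x|_{x=0}$. The choice $\rho=1+x$ gives \eqref{2.2}. Such data are dense, so existence, \eqref{2.2} and the integrated form of \eqref{2.3} follow in general.

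If all the data vanish, take $\phi=\psi_l\int_t^TS_l(s-t)^*\zeta(s)\,ds$ with $\zeta\in C_0^\infty((0,T)\times(0,R))$. Since $\phi_x|_{x=0}=0$ and $\cL\phi=-\zeta\psi_l$, we find that $u=0$, and then $\mu_1=0$.
\end{proof}

For $\nu_1=0$, $f=0$ the solution is $S(t)u_0$. The solution for $u_0=0$, $\nu_1=0$ is denoted by $\cG f$.

\begin{lemma}\label{L2.2}
Let $u_n$ be weak solutions of \eqref{2.1} with $f=\partial_xg_n$ and arbitrary controls. Suppose that $u_n$ are bounded in $X(Q_T)$ and $g_n\in L_2(Q_T)$ are bounded in $L_{4/3}(0,T;L_2)$. Then a subsequence of $u_n$ converges in $L_2(Q_T)$ and in $C_w([0,T];L_2)$.
\end{lemma}

\begin{proof}
For each $l$ the coefficients $u_{nl}(t,x)$ of $\psi_l$ are bounded in $L_2(0,T;H_0^1(0,R))$. By the equation, their time derivatives are bounded in $L_{4/3}(0,T;H^{-2}(0,R))$. Apply the Aubin--Lions and Arzel\`a--Ascoli theorems for each $l$ and take a diagonal subsequence. The part of $u_n$ with $\lambda_l>\lambda$ is $O(\lambda^{-1/2})$ in $L_2(Q_T)$ uniformly in $n$, which completes the proof.
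\end{proof}

\begin{lemma}\label{L2.3}
The semigroup $S(t)$ is bounded and strongly continuous in $E$. For $0<t\le T$ it extends to a bounded operator from $V'$ to $V$, and
\begin{equation}\label{2.4}
\|S(t)\|_{V'\to E}\le ct^{-7/8}.
\end{equation}
\end{lemma}

\begin{proof}
We first show that $S(t)$ is bounded in $V$. In this step all norms are taken over $(0,R)$, and constants do not depend on $l$ and $t$. Let $\kappa=(1+|b|+\lambda_l)^{1/2}$. Since $\kappa^2\|\varphi'\|\le\varepsilon\|\varphi\|_{H^3}+c(\varepsilon)\kappa^3\|\varphi\|$, the quantities $\|A_l\varphi\|+\kappa^3\|\varphi\|$ and $\|\varphi\|_{H^3}+\kappa^3\|\varphi\|$ are equivalent on $D(A_l)$. The first one does not increase under $S_l(t)$. Therefore
\[
\|S_l(t)\varphi\|_{H^3}\le c\bigl(\|\varphi\|_{H^3}+\kappa^3\|\varphi\|\bigr),\qquad\varphi\in H_0^3 .
\]
Let $k(s,\varphi)$ be the infimum of $\|\varphi-\varphi_1\|+s\|\varphi_1\|_{H^3}$ over $\varphi_1\in H^3$, and let $k_0(s,\varphi)$ be the infimum over $\varphi_1\in H_0^3$. For $s\le\kappa^{-3}$ apply the last estimate to $\varphi_1$ and use $\|\varphi_1\|\le\|\varphi\|+\|\varphi-\varphi_1\|$. For other $s$ use $k(s,S_l(t)\varphi)\le\|\varphi\|$. This gives
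\[
k(s,S_l(t)\varphi)\le ck_0(s,\varphi)+c\min(1,s\kappa^3)\|\varphi\| .
\]
Now take the norms in $L_2(\mathbb R_+;s^{-5/3}ds)$. Since $(L_2,H^3)_{1/3,2}=H^1$ and $(L_2,H_0^3)_{1/3,2}=H_0^1$ (see \cite[Ch.~1]{LM}), we obtain
\[
\|S_l(t)\varphi\|_{H^1}\le c(\|\varphi'\|+\kappa\|\varphi\|),\qquad \varphi\in H_0^1 .
\]
Summation over $l$ yields $\|S(t)\|_{V\to V}\le c$. Boundedness and strong continuity in $E$ follow by interpolation and density.

Next, by \eqref{2.2},
\[
t\|S(t)\varphi\|_V^2\le c\int_0^t\|S(s)\varphi\|_V^2\,ds\le c\|\varphi\|^2 .
\]
Thus $\|S(t)\|_{L_2\to V}\le ct^{-1/2}$ and $\|S(t)\|_{L_2\to E}\le ct^{-3/8}$. The same holds for $S(t)^*=JS(t)J$, so by duality $\|S(t)\|_{V'\to L_2}\le ct^{-1/2}$. It remains to write $S(t)=S(t/2)S(t/2)$.
\end{proof}

\begin{lemma}\label{L2.4}
The operator $\cG$ is compact from $F$ to $Y$. In particular, if $f_N\rightharpoonup0$ weakly in $F$, then $\|\cG f_N\|_Y\to0$.
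\end{lemma}

\begin{proof}
By density, $(\cG f)(t)=\int_0^tS(t-s)f(s)\,ds$ for $f\in F$. By Lemma~\ref{L2.3} the operators $S(t):V'\to E$ are compact. Writing $S(t)=S(t-\delta)S(\delta)$, we see that they are norm continuous for $t>0$. By \eqref{2.4} their norm belongs to $L_{10/9}(0,T)$. Hence the kernel $S(t)$ is a limit in $L_{10/9}$ of finite sums $\sum k_j(t)C_j$ with smooth scalar functions $k_j$ and compact operators $C_j:V'\to E$. Such kernels define compact operators $F\to Y$ by the Arzel\`a--Ascoli theorem. By H\"older's inequality these operators converge to $\cG$ in norm.
\end{proof}

We call $h\in Y$ a \emph{free solution} if it is a weak solution of \eqref{2.1} with $f=0$ and some control. A free solution with $h(0)=h(T)=0$ is called a \emph{loop}. Put $S_T=S(T)$ and $M=\ker(\Id-S_TS_T^*)$. Since $S_T$ is bounded from $L_2$ to $V$, the space $M$ is finite-dimensional and lies in $V$. Let $P$ be the orthogonal projection of $L_2$ onto $M$.

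\begin{lemma}\label{L2.5}
There is a bounded linear operator $\Gamma:E\to Y$ such that $\Gamma\varphi$ is a free solution, the norm of its control is at most $c\|\varphi\|$, and
\[
(\Gamma\varphi)(0)=0,\qquad(\Gamma\varphi)(T)=\varphi-P\varphi .
\]
Moreover, $Ph(T)=0$ for every free solution $h$ with $h(0)=0$.
\end{lemma}

\begin{proof}
The self-adjoint operator $D=\Id-S_TS_T^*+P$ has trivial kernel, and $D-\Id$ is bounded from $L_2$ to $V$. By the Fredholm alternative $D$ is invertible both in $L_2$ and in $E$. Put $\beta=D^{-1}\varphi$ and
\[
(\Gamma\varphi)(t)=S(T-t)^*\beta-S(t)S_T^*\beta .
\]
The first term is the reversal of $S(t)J\beta$. By \eqref{2.3} with $\rho=1$ it is a free solution whose control has norm at most $\|\beta\|$. Since $PD=P$, we have $(\Gamma\varphi)(T)=D\beta-P\beta=\varphi-P\varphi$.

For $p\in M$ the free solution $v=S(t)S_T^*p$ satisfies $v(T)=p$ and $\|v(0)\|\le\|v(T)\|$. By \eqref{2.3} with $\rho=1$, both its traces $\nu_1$ and $\mu_1$ vanish. The polarized form of the same equality gives $(h(T),p)=(h(0),v(0))=0$.
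\end{proof}

\section{Existence and uniqueness of solutions}\label{S3}

\begin{lemma}\label{L3.1}
Let $\|u_0\|\le r$ and $\nu_1=0$. Then problem \eqref{1.1}--\eqref{1.4} has a weak solution with $\|\mu_1\|_{L_2(B_T)}\le\|u_0\|$ and $\|u\|_{L_2(0,T;V)}\le c(r,T)\|u_0\|$.
\end{lemma}

\begin{proof}
Let $g_n(0)=0$ and $g_n'(s)=\max(-n,\min(s,n))$. By \eqref{2.2}, the map $u\mapsto S(\cdot)u_0-\cG\partial_xg_n(u)$ is a contraction in $X(Q_{t_0})$ for a small $t_0$ independent of $u_0$. So the equation $\cL u+\partial_xg_n(u)=0$ has a solution $u_n\in X(Q_T)$ with the given data. For $\rho=\rho(x)$ the last term of \eqref{2.3} equals
\[
2\int\rho'\Bigl(\int_0^{u_n}sg_n'(s)\,ds\Bigr).
\]
It vanishes for $\rho=1$, whence $\|u_n(t)\|^2+\|\mu_{1n}\|_{L_2(B_t)}^2=\|u_0\|^2$. For $\rho=1+x$, by \eqref{1.8}, it does not exceed
\[
\|u_n\|_{L_3}^3\le c\|u_n\|^{3/2}\|u_n\|_V^{3/2}\le\tfrac12\|u_n\|_V^2+c\|u_0\|^6 .
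\]
This gives the stated bounds for $u_n$. Since $|g_n(s)|\le s^2$, the functions $g_n(u_n)$ are bounded in $L_{4/3}(0,T;L_2)$. By Lemma~\ref{L2.2} we may assume that $u_n\to u$ almost everywhere and in $C_w([0,T];L_2)$, and that $\mu_{1n}\rightharpoonup\mu_1$. Then $g_n(u_n)\rightharpoonup u^2/2$ in $L_{4/3}(0,T;L_2)$, and \eqref{1.6} follows in the limit.
\end{proof}

\begin{lemma}\label{L3.2}
Problem \eqref{1.1}--\eqref{1.4} has at most one weak solution in the space $L_{4d}(0,T;L_4)$. Such a solution belongs to $X(Q_T)$ and satisfies
\begin{equation}\label{3.1}
\|u(T)\|^2+\|\mu_1\|_{L_2(B_T)}^2=\|u_0\|^2+\|\nu_1\|_{L_2(B_T)}^2 .
\end{equation}
For $d=1$ every weak solution lies in this space.
\end{lemma}

\begin{proof}
The last assertion follows from \eqref{1.8}. Since $u^2\in L_2(Q_T)$, Lemma~\ref{L2.1} applies with $f=-\frac12(u^2)_x$. It gives $u\in X(Q_T)$ and, as $\int u^2u_x=0$, equality \eqref{3.1}. For two solutions put $z=u-\widetilde u$, $v=u+\widetilde u$. By \eqref{2.3} with $\rho=1+x$ and \eqref{1.8},
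\begin{align*}
\frac d{dt}\int\rho z^2+\|z\|_V^2&\le c\|z\|^2+c\|v\|_{L_4}\|z\|_{L_4}\|z\|_V\\
&\le\|z\|_V^2+c\bigl(1+\|v\|_{L_4}^{4d}\bigr)\|z\|^2 .
\end{align*}
Gronwall's lemma yields $z=0$.
\end{proof}

Put $\cN(u)=-\frac12\cG\partial_x(u^2)$ and $\Phi(u)=u-\cN(u)$. Since $E\subset L_4$, Lemma~\ref{L2.4} shows that $\cN$ is a bounded quadratic map of $Y$ into itself. If $u\in Y$ and $\Phi(u)$ is a free solution, then $u$ is a weak solution of \eqref{1.1} with the same initial value and the same control as $\Phi(u)$.

We shall need families depending on a parameter. Let $K$ be a compact metric space, $\mathbf Y=C(K;Y)$ and $\mathbf F=C(K;F)$. All operators act on such families pointwise in the parameter.

\begin{lemma}\label{L3.3}
For every $r>0$ there are $\delta,c>0$ with the following property. Let $v,h\in\mathbf Y$, where $\|h\|_{\mathbf Y}\le\delta$ and $\|v\|_{L_4}\le r$ for all $t$ and all values of the parameter. Then the equation
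\[
z+\cG\partial_x\bigl(vz+\tfrac12z^2\bigr)=h
\]
has a solution $z\in\mathbf Y$ with $\|z\|_{\mathbf Y}\le c\|h\|_{\mathbf Y}$.
\end{lemma}

\begin{proof}
Equip $\mathbf Y$ with the equivalent norm $\max_{K\times[0,T]}e^{-\lambda t}\|z\|_E$. By \eqref{2.4} the norm of the operator $z\mapsto\cG\partial_x(vz)$ is then at most $cr\int_0^\infty s^{-7/8}e^{-\lambda s}ds$. This is less than $1/2$ for a large $\lambda=\lambda(r)$. Hence $z\mapsto z+\cG\partial_x(vz)$ is invertible in $\mathbf Y$, and the norm of the inverse is bounded in terms of $r$. The contraction principle in a small ball finishes the proof.
\end{proof}

\section{Simulation of internal forces}\label{S4}

Let $W$ be the space of smooth functions on $\overline Q_T$ which vanish for $x=0$, for $x=R$, and for $(t,y)$ outside a compact subset of $B_T$. For $w\in W$ the function
\[
\cB w=w-\cG\cL w
\]
is the free solution with zero initial value and the control $w_x|_{x=R}\in C_0^\infty(B_T)$. Let $\mathbf W$ consist of finite sums $\sum\alpha_jw_j$ with $\alpha_j\in C(K)$, $w_j\in W$.

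\begin{definition}
A family $g\in\mathbf F$ is \emph{removable} if for all $u\in\mathbf Y$ and $\varepsilon>0$ there are $\widetilde u\in\mathbf Y$ and $w\in\mathbf W$ such that
\[
\Phi(\widetilde u)=\Phi(u)-\cG g+\cB w,\qquad\max_K\|\widetilde u(T)-u(T)\|_E<\varepsilon .
\]
\end{definition}

In other words, the force $g$ can be exchanged for a boundary control with an arbitrarily small change of the final state.

\begin{theorem}\label{T4.1}
Every $g\in\mathbf F$ is removable.
\end{theorem}

A sum of two removable families is removable, since the terms can be removed one after the other. The set of removable families is also closed. Indeed, let $g_n$ be removable and $g_n\to g$. Since
\begin{equation}\label{4.1}
\Phi(u+z)-\Phi(u)=z+\cG\partial_x\bigl(uz+\tfrac12z^2\bigr),
\end{equation}
Lemma~\ref{L3.3} provides $u_n\to u$ in $\mathbf Y$ with $\Phi(u_n)=\Phi(u)-\cG(g-g_n)$. It remains to apply the definition to $g_n$ and $u_n$ for one large $n$. Consequently,
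\[
\cC=\{g\in F:\ \alpha g\text{ is removable for every }\alpha\in C(K),\ \alpha\ge0\}
\]
is a closed convex cone containing zero. The next lemma produces new elements of it.

\begin{lemma}\label{L4.1}
Let $w_N\in W$ and $f_N\in F$ be sequences such that
\begin{equation}\label{4.2}
w_N\rightharpoonup0,\quad w_N^2\rightharpoonup m\quad\text{$*$-weakly in }L_\infty(Q_T),\qquad
\cL w_N-f_N\rightharpoonup0\quad\text{in }F .
\end{equation}
If all $f_N\in\cC$, then $-\frac12m_x\in\cC$.
\end{lemma}

\begin{proof}
Let $g=-\frac12m_x$. Take $u\in\mathbf Y$ and $\alpha\in C(K)$, $\alpha\ge0$, and put $\beta=\sqrt\alpha$. We seek $u_N=u+\beta w_N+z_N$ such that
\begin{equation}\label{4.3}
\Phi(u_N)=\Phi(u)-\cG(\alpha g)+\cB(\beta w_N)+\cG(\beta f_N).
\end{equation}
By \eqref{4.1} this is the equation
\[
z_N+\cG\partial_x\bigl((u+\beta w_N)z_N+\tfrac12z_N^2\bigr)=h_N,
\]
where
\[
h_N=-\beta\,\cG(\cL w_N-f_N)-\beta\,\cG\partial_x(uw_N)-\tfrac12\alpha\,\cG\partial_x(w_N^2-m).
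\]
By \eqref{4.2} and Lemma~\ref{L2.4}, the first and the third terms of $h_N$ tend to zero in $\mathbf Y$. For the same reason the uniformly bounded operators $v\mapsto\cG\partial_x(vw_N)$ in $Y$ tend to zero pointwise. Hence they do so uniformly on the compact set $u(K)$, and $\|h_N\|_{\mathbf Y}\to0$.

The functions $u+\beta w_N$ are bounded in $L_4$ uniformly in $N$, $t$ and the parameter. So for large $N$ Lemma~\ref{L3.3} gives solutions $z_N$, and $\|z_N\|_{\mathbf Y}\to0$. As $w_N(T)=0$, we can fix $N$ for which $\max_K\|u_N(T)-u(T)\|_E<\varepsilon/2$. The family $\beta f_N$ is removable. Applying the definition to it, with $u_N$ and $\varepsilon/2$, we exchange the last term of \eqref{4.3} for a boundary control.
\end{proof}

Now we construct the waves. For a unit vector $\e\in\mathbb R^d$ let $\partial_\e=\e\cdot\nabla_y$.

\begin{lemma}\label{L4.2}
Let $a\in C_0^\infty(B_T)$. There are sequences $w_N\in W$ and $f_N$ satisfying \eqref{4.2} in each of the following two situations:
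\begin{enumerate}
\item[(i)] $f_N=0$ and $m=\frac12a^2(t,y-\theta x\e)$, where $\theta>0$ is any sufficiently small number;
\item[(ii)] $f_N=\partial_\e c_N(t,y)$ with $c_N\in C_0^\infty(B_T)$, and $m=a^2(t,y)(1+\varkappa\cos kx)$, where $k>0$ and $\varkappa=\pm1$ are arbitrary.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\xi\in[0,1]$ and $N\ge1$ put
\[
\tau=N^3(\xi^3+\xi),\qquad\Theta=\tau t+N\e\cdot y .
\]
The equation $z^3-z+i(\xi^3+\xi)=0$ has the roots
\[
z_0=i\xi,\qquad z_\pm=-\frac{i\xi}2\pm\Bigl(1+\frac{3\xi^2}4\Bigr)^{1/2}.
\]
They are simple, so the numbers $\gamma_j=2iz_j/(1-3z_j^2)$, $j\in\{0,+,-\}$, are bounded uniformly in $\xi$. Note that $\gamma_0=-\theta$, where $\theta=2\xi/(1+3\xi^2)$. For a smooth complex function $h(t,x,y)$ direct differentiation gives
\begin{multline}\label{4.4}
\cL\bigl(e^{i\Theta+Nz_jx}h\bigr)=e^{i\Theta+Nz_jx}\Bigl[N^2(3z_j^2-1)(h_x-\gamma_j\partial_\e h)\\
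+N\bigl(bz_jh+3z_jh_{xx}+z_j\Delta_yh+2i\partial_\e h_x\bigr)+\cL h\Bigr].
\end{multline}

Fix a smooth function $\eta(x)$ equal to $1$ near $x=0$ and to $0$ near $x=R$. For a complex function $q(t,y)$ define the boundary layers
\begin{align*}
\ell_-[q]&=e^{Nz_-x}\eta(x)\bigl(q+\gamma_-x\,\partial_\e q\bigr),\\
\ell_+[q]&=e^{Nz_+(x-R)}\eta(R-x)\bigl(q+\gamma_+(x-R)\,\partial_\e q\bigr).
\end{align*}
In the situation (i) let $\xi>0$ be small and fixed, and let $\varkappa=0$. In the situation (ii) let $\xi=k/N$, so that $\tau=kN^2+k^3$ and $\theta\to0$. In both situations $N/\tau\to0$. Put
\begin{equation}\label{4.5}
\begin{gathered}
H_N=e^{iN\xi x}a(t,y-\theta x\e)+\varkappa a(t,y),\\
G_N=H_N-\ell_-\bigl[H_N|_{x=0}\bigr]-\ell_+\bigl[H_N|_{x=R}\bigr],\\
w_N=\Re\bigl(e^{i\Theta}G_N\bigr),\qquad f_N=\frac{\varkappa\tau}N\,\partial_\e\Re\bigl(e^{i\Theta}a\bigr).
\end{gathered}
\end{equation}
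The function $G_N$ vanishes for $x=0$ and $x=R$. Hence $w_N\in W$ as soon as $\theta R$ is less than the distance from the support of $a$ to $(0,T)\times\partial\omega$.

Call a sequence of functions \emph{tame} if the functions and their first derivatives in $t$ and $y$ are uniformly bounded in $Q_T$. No condition is imposed on derivatives in $x$. The sequence $G_N$ is tame. We claim that
\begin{equation}\label{4.6}
\cL w_N-f_N=N\Re\bigl(e^{i\Theta}g_N\bigr)\quad\text{with a tame sequence }g_N .
\end{equation}
There are three kinds of terms. For $h=a(t,y-\theta x\e)$ and $j=0$, the term of order $N^2$ in \eqref{4.4} vanishes. For the amplitude $h=\eta(q+\gamma_-x\partial_\e q)$ of the left layer,
\[
h_x-\gamma_-\partial_\e h=\eta'(q+\gamma_-x\partial_\e q)-\gamma_-^2x\eta\,\partial_\e^2q .
\]
This is a tame sequence multiplied by $x$, and $N^2x|e^{Nz_-x}|\le N^2xe^{-Nx}\le N$. The right layer is treated in the same way with $R-x$ in place of $x$. Finally,
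\[
\cL\bigl(e^{i\Theta}a\bigr)-\frac\tau N\partial_\e\bigl(e^{i\Theta}a\bigr)=e^{i\Theta}\Bigl(a_t-\frac\tau N\partial_\e a\Bigr),
\]
and $\tau/N=O(N)$ whenever $\varkappa\ne0$. This proves \eqref{4.6}.

Since
\begin{equation}\label{4.7}
Ne^{i\Theta}g_N=-i\partial_\e\bigl(e^{i\Theta}g_N\bigr)+ie^{i\Theta}\partial_\e g_N,
\end{equation}
the sequence \eqref{4.6} is bounded in $L_\infty(0,T;V')$. Integration by parts in $t$ shows that its pairing with any element of $C^1([0,T];V)$ is $O(N/\tau)$. Hence it tends to zero weakly in $F$.

Integration by parts in $t$ also shows that $w_N$ and
\[
w_N^2-\tfrac12|G_N|^2=\tfrac12\Re\bigl(e^{2i\Theta}G_N^2\bigr)
\]
tend to zero $*$-weakly in $L_\infty(Q_T)$. The boundary layers are bounded and tend to zero for $0<x<R$. Therefore $m=\lim\frac12|H_N|^2$. This limit equals $\frac12a^2(t,y-\theta x\e)$ in the situation (i) and $\frac12a^2|e^{ikx}+\varkappa|^2$ in the situation (ii).
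\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4.1}]
Every $c\in C_0^\infty(B_T)$ is a difference of two squares of functions from $C_0^\infty(B_T)$. Indeed, $4c=(c+\chi)^2-(c-\chi)^2$ if $\chi\in C_0^\infty(B_T)$ equals $1$ on the support of $c$.

By Lemmas~\ref{L4.1} and~\ref{L4.2}(i), for small $\theta>0$,
\[
\frac\theta4\,\bigl(\partial_\e(a^2)\bigr)(t,y-\theta x\e)\in\cC .
\]
Divide by $\theta/4$ and let $\theta\to0$. Since $\cC$ is a closed cone, $\partial_\e(a^2)\in\cC$. Replacing $\e$ by $-\e$, we also get $-\partial_\e(a^2)\in\cC$. Hence $\partial_\e c\in\cC$ for all $c\in C_0^\infty(B_T)$.

In particular, the forces $f_N$ of Lemma~\ref{L4.2}(ii) belong to $\cC$. A second application of Lemma~\ref{L4.1} gives $\pm a^2\sin kx\in\cC$. Thus $\cC$ contains all finite sums
\[
\sum_jc_j(t,y)\sin\frac{\pi jx}R,\qquad c_j\in C_0^\infty(B_T).
\]
They are dense in $L_{10}(0,T;L_2)$ and therefore in $F$, so $\cC=F$. By a partition of unity on $K$, the finite sums $\sum\alpha_jg_j$ with $\alpha_j\in C(K)$, $\alpha_j\ge0$, $g_j\in F$ are dense in $\mathbf F$. All of them are removable, and the theorem follows.
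\end{proof}

\section{Boundary controllability}\label{S5}

We begin with a local construction. For $\varphi\in E$ and a loop $h$ consider in $Y$ the equation
\begin{equation}\label{5.1}
u=h+S(\cdot)\varphi+\cN(u)-\Gamma\bigl(S_T\varphi+\cN(u)(T)\bigr).
\end{equation}
If $\|\varphi\|_E+\|h\|_Y$ is small, the contraction principle gives a solution which depends continuously on $(\varphi,h)$ and satisfies
\begin{equation}\label{5.2}
\|u-h\|_Y\le c\bigl(\|\varphi\|_E+\|h\|_Y^2\bigr).
\end{equation}
By Lemma~\ref{L2.5}, $u$ is a weak solution of \eqref{1.1} with
\begin{equation}\label{5.3}
u(0)=\varphi,\qquad u(T)=PS_T\varphi+P\cN(u)(T)\in M .
\end{equation}
The difference between the controls of $u$ and $h$ is also bounded in $L_2(B_T)$ by the right side of \eqref{5.2}. Denote the final state $u(T)$ by $\Psi(\varphi,h)$.

\begin{lemma}\label{L5.1}
Let $r,T>0$ and $\|u_0\|_V\le r$. Then there is a weak solution $u\in C([0,2T];E)$ of \eqref{1.1} such that $u(0)=u_0$ and $u(2T)=0$. The norms of its traces $\nu_1$ and $\mu_1$ in $L_2(B_{2T})$ are at most $c(r,T)$.
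\end{lemma}

\begin{proof}
The map $PS_T:L_2\to M$ is onto, because $PS_TS_T^*p=p$ for $p\in M$. Since $\dim M<\infty$, its restriction to the dense subspace $C_0^\infty(\Omega)$ is onto as well. Choose a linear map $p\mapsto\varphi_p$ from $M$ to $C_0^\infty(\Omega)$ with $PS_T\varphi_p=p$.

For a small $\delta>0$ let
\[
K=\{u_0:\|u_0\|_V\le r\}\times\{p\in M:\|p\|\le\delta\},
\]
where the first factor carries the metric of $E$. This space is compact. Define $U\in\mathbf Y$ by
\[
U(t)=\Bigl(1-\frac tT\Bigr)S(t)u_0+\frac tT\varphi_p .
\]
This function solves the linear problem with the initial value $u_0$, zero control and the force $f=T^{-1}(\varphi_p-S(t)u_0+t\cL\varphi_p)$. Hence
\[
\Phi(U)=S(\cdot)u_0+\cG g,\qquad g=f+\tfrac12(U^2)_x\in\mathbf F .
\]
By Theorem~\ref{T4.1} there are $\widetilde u\in\mathbf Y$ and $w\in\mathbf W$ with
\[
\Phi(\widetilde u)=S(\cdot)u_0+\cB w,\qquad\max_K\|\widetilde u(T)-\varphi_p\|_E<\delta^2 .
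\]
Thus $\widetilde u=\widetilde u_{u_0,p}$ is a weak solution of \eqref{1.1} starting at $u_0$. Its control $w_x|_{x=R}$ is bounded in $L_2(B_T)$ uniformly on $K$.

Continue it to $[T,2T]$ by the solution of \eqref{5.1} with $\varphi=\widetilde u_{u_0,p}(T)$ and $h=0$. By \eqref{5.2} and \eqref{5.3}, the final state satisfies
\[
\|\Psi(\widetilde u_{u_0,p}(T),0)-p\|\le c\delta^2,
\]
where $c$ does not depend on $\delta$. Fix $\delta$ so small that this construction applies and $c\delta\le1$. Then for each $u_0$ the continuous map $p\mapsto p-\Psi(\widetilde u_{u_0,p}(T),0)$ sends the ball $\|p\|\le\delta$ of $M$ into itself. By Brouwer's theorem it has a fixed point, and for this $p$ the final state is zero. The control is bounded uniformly in $u_0$, and the bound on $\mu_1$ follows from \eqref{3.1}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T1} and~\ref{T2}]
Let $\|u_0\|,\|u_T\|\le r$. Start with the solution of Lemma~\ref{L3.1}. There is $t_0\in(0,T/6)$ such that $\|u(t_0)\|_V\le c(r,T)\|u_0\|$. From $t_0$ on use Lemma~\ref{L5.1}, with $T/6$ in place of $T$, and then extend the solution by zero. We obtain a weak solution on $[0,T/2]$ which joins $u_0$ to $0$. Both its traces $\nu_1$ and $\mu_1$ are bounded by $c(r,T,b,\Omega)$.

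In the same way join $Ju_T$ to $0$ on $[0,T/2]$. By Remark~\ref{R1} the reversed solution joins $0$ to $u_T$, and its control obeys the same bound. Concatenation gives a weak solution which satisfies \eqref{1.2} and \eqref{1.5}. For $d=1$ it is unique and belongs to $X(Q_T)$ by Lemma~\ref{L3.2}.

If $d=2$ and $u_0,u_T\in V$, omit the step based on Lemma~\ref{L3.1}. The solution then belongs to $C([0,T];E)\subset C([0,T];L_4)$, and Lemma~\ref{L3.2} applies again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
In view of the preceding proof and \eqref{3.1}, it suffices to steer a small $\varphi\in E$ to zero, in any given time $T$, by a control of norm at most $c\|\varphi\|_E^{1/2}$. If $M=\{0\}$, this is done by \eqref{5.1} with $h=0$. Let $n=\dim M\ge1$.

\emph{Step 1. Reflected beams.} In \eqref{4.5} take $\e=1$, $\varkappa=0$, a fixed $\xi\in(0,1)$, $N=\lambda_l^{1/2}\to\infty$, and
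\[
a=\chi(t)\bigl(2+\cos(ky-\sigma)\bigr)^{1/2},\qquad\chi\in C_0^\infty(0,T),\quad k\in\frac\pi L\mathbb N,\quad\sigma\in\mathbb R .
\]
This defines $w_N$ for all $y\in\mathbb R$. Since $e^{2iNL}=1$ in the case a) and $e^{2iNL}=-1$ in the case c), the function
\[
v_N(t,x,y)=w_N(t,x,y)-w_N(t,x,-y)
\]
satisfies \eqref{1.4}. It vanishes for $x=0,R$ and for $t=0,T$.

The proof of Lemma~\ref{L4.2} applies to both terms of $v_N$. The only difference is that pairing \eqref{4.7} with an element of $V$ now produces terms at $y=0,L$, which are bounded by the trace theorem. The product of the two terms of $v_N$ is a sum of tame sequences multiplied by $e^{\pm2i\tau t}$ or $e^{\pm2iNy}$, so it tends to zero $*$-weakly. Therefore $v_N$ satisfies \eqref{4.2} with $f_N=0$ and
\[
m=\tfrac12a^2(t,y-\theta x)+\tfrac12a^2(t,-y-\theta x)=\chi^2(t)\bigl(2+\cos ky\,\cos(k\theta x+\sigma)\bigr).
\]

The function $\widetilde h_N=v_N-\cG\cL v_N$ is a free solution with $\widetilde h_N(0)=0$. By Lemma~\ref{L2.5}, $h_N=\widetilde h_N-\Gamma(\widetilde h_N(T))$ is a loop. By Lemma~\ref{L2.4}, $\|h_N-v_N\|_Y\to0$. Consequently
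\begin{equation}\label{5.4}
P\cN(h_N)(T)\to q\equiv-\tfrac12P(\cG m_x)(T),\qquad\|\cG\partial_x(vh_N)\|_Y\to0\quad\forall v\in Y .
\end{equation}

\emph{Step 2. The vectors $q$ span $M$.} Let $p\in M$ be orthogonal to all of them. Then $\int_0^T(m_x,S(T-t)^*p)\,dt=0$. Letting $\chi^2$ concentrate at $t=T$, we get
\[
\int p(x,y)\cos ky\,\sin(k\theta x+\sigma)\,dxdy=0
\]
for all $\sigma$ and all $\theta$ from an interval. The Fourier transform of a compactly supported function is analytic, so $\int_0^Lp\cos ky\,dy\equiv0$ for every $k=\pi j/L$, $j\ge1$. Thus $p$ does not depend on $y$. But $p\in V$ vanishes for $y=0$, whence $p=0$.

\emph{Step 3. The fixed point.} Choose among the vectors $q$ a basis $q_1,\dots,q_n$ of $M$. The vectors $q_{n+j}=-q_j$ are of the same type, with $\sigma+\pi$ in place of $\sigma$. Write $p=\sum_{j\le2n}\alpha_j(p)q_j$ with continuous functions $\alpha_j\ge0$ on $M$. Choose loops $h^1,\dots,h^{2n}$ from the corresponding sequences $h_N$, one after another, each with $N$ large enough. By \eqref{5.4} the mixed products can be made arbitrarily small, so that the loops $h_p=\sum\alpha_j(p)^{1/2}h^j$ satisfy
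\[
\|P\cN(h_p)(T)-p\|\le\tfrac12\qquad\text{for }\|p\|\le1 .
\]
Let $\|\varphi\|_E=\delta\varepsilon^2$ with $\delta\le1$, and solve \eqref{5.1} with $h=\varepsilon h_p$. By \eqref{5.2} and \eqref{5.3},
\[
\|\varepsilon^{-2}\Psi(\varphi,\varepsilon h_p)-p\|\le\tfrac12+c\delta+c\varepsilon\le1
\]
for a small fixed $\delta$ and all small $\varepsilon$. Brouwer's theorem, applied to $p\mapsto p-\varepsilon^{-2}\Psi(\varphi,\varepsilon h_p)$, gives $p$ with $\Psi(\varphi,\varepsilon h_p)=0$. The norm of the control is at most $c\varepsilon\le c_1\|\varphi\|_E^{1/2}$.
\end{proof}

\section{Controls on a part of the side}\label{S6}

\begin{proof}[Proof of Theorem~\ref{T4}]
Let $\mathcal U_n$ be the set of weak solutions on $[0,1/n]$ such that $\|u\|_{X(Q_{1/n})}\le n$ and the control vanishes for $y\in\omega_0$. By translation in time, every state under consideration belongs to one of the sets $Z_n=\{u(1/n):u\in\mathcal U_n\}$. We show that these sets are nowhere dense.

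Choose $[y_0-\delta,y_0+\delta]\subset\omega_0$ with $0<\delta\le1/2$ and put
\[
\rho=\bigl(x-R+\delta^2-(y-y_0)^2\bigr)_+^4 .
\]
In $\overline\Omega$ this function vanishes for $|y-y_0|\ge\delta$ and satisfies $|\rho_y|\le\rho_x$ and $\rho\le\rho_x$. Hence, for any function $z$,
\[
3\rho_xz_x^2+2\rho_yz_xz_y+\rho_xz_y^2\ge\tfrac12\rho|\nabla z|^2 .
\]
For $u,\widetilde u\in\mathcal U_n$ put $z=u-\widetilde u$, $v=u+\widetilde u$, and apply \eqref{2.3} to $z$ with $f=-\frac12(vz)_x$. The term containing the control vanishes, and
\begin{multline*}
\frac d{dt}\|\sqrt\rho\,z\|^2+\tfrac12\|\sqrt\rho\,\nabla z\|^2\\
\le c\|z\|^2+c\|v\|_{L_4}\|z\|_{L_4}\|z\|+\|v\|_{L_4}\|\sqrt\rho\,z\|_{L_4}\|\sqrt\rho\,z_x\| .
\end{multline*}
Since $\sqrt\rho\in C^1(\overline\Omega)$, inequality \eqref{1.8} bounds the last term by
\[
\tfrac12\|\sqrt\rho\,\nabla z\|^2+c\|z\|^2+c\|v\|_{L_4}^4\|\sqrt\rho\,z\|^2 .
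\]
The set $\mathcal U_n$ is bounded in $L_4(Q_{1/n})$. Apply Gronwall's lemma on $[s,1/n]$ and average over $s\in(0,1/n)$. This gives
\[
\|\sqrt\rho\,z(1/n)\|^2\le c(n)\|z\|_{L_2(Q_{1/n})} .
\]
By Lemma~\ref{L2.2} the set $\mathcal U_n$ is precompact in $L_2(Q_{1/n})$. Therefore $\sqrt\rho\,Z_n$ is precompact in $L_2$. Multiplication by $\sqrt\rho$ is not a compact operator in $L_2$, so the closure of $Z_n$ contains no ball.
\end{proof}

\end{document}
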